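\documentclass[reqno]{amsart}
\usepackage{amssymb,bm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\bu}{\mathbf u}
\newcommand{\bp}{\mathbf p}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}

\begin{document}

\title[Conical vortex breakdown]{Conical vortex breakdown for 3-D axisymmetric inviscid flows with contact discontinuities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{axisymmetric, contact discontinuity, flow force, free boundary problem, steady Euler system, subsonic, swirl, vortex breakdown}
\subjclass[2020]{35Q31, 35R35, 35J20, 76B47, 76N10}

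\begin{abstract}
We prove that a swirling jet surrounded by gas at rest can open into a hollow cone. Given a columnar jet, we construct a steady axisymmetric weak solution of the Euler system in $\R^3$ which tends to the jet upstream, leaves the axis at a vertex, and spreads downstream as a thin sheet between two free boundaries. The angle of the cone is given by an explicit formula. For an ideal gas, the result covers nearly uniform jets with weak swirl at every subsonic Mach number, and swirl comparable to the axial speed at low Mach number. For an incompressible jet with uniform axial velocity and nonincreasing angular velocity, we determine the exact range of swirl in which such a flow exists. Its endpoint is the breakdown criterion of Billant, Chomaz and Huerre.
\end{abstract}
\maketitle

\section{Introduction}

An ideal polytropic gas in steady motion, with density $\rho$, velocity $\bu$ and pressure $p$, obeys the Euler system
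\begin{equation}\label{euler}
\dv(\rho\bu)=0,\qquad \dv(\rho\bu\otimes\bu+p\,\mathbb I)=0,\qquad \dv(\rho\bu B)=0,
\end{equation}
where $B=\frac12|\bu|^2+\frac{\gamma p}{(\gamma-1)\rho}$ and $\gamma>1$. The flow is subsonic if $|\bu|^2<\gamma p/\rho$. We also treat the incompressible system, in which the third equation is replaced by $\dv\bu=0$.

A \emph{weak solution} is a bounded triple with $\inf\rho>0$ that satisfies the system in the sense of distributions. Suppose that a weak solution is smooth on each side of a surface $\Gamma$ with normal $\mathbf n$. We call $\Gamma$ a \emph{contact discontinuity} if $\bu\cdot\mathbf n=0$ on both sides, $p$ is continuous, and $\bu$ jumps. We use cylindrical coordinates $(x,r,\theta)$ and write $\bu=u_x\mathbf e_x+u_r\mathbf e_r+u_\theta\mathbf e_\theta$. The flow is \emph{axisymmetric} if $u_x,u_r,u_\theta,\rho,p$ do not depend on $\theta$.

Bae and Park \cite{BP} constructed axisymmetric subsonic jets with small swirl, separated from gas at rest by a contact discontinuity. They showed that the radial velocity dies out downstream, and that swirl keeps the pressure from becoming constant. Swirling backgrounds, two moving layers and finite cylinders are treated in \cite{BY}, \cite{Pa} and \cite{WZ}, respectively. In all these works the discontinuity is a small perturbation of a cylinder. There are also non-perturbative results on jets \cite{ACF85,Li1,Li2} and on plane contact discontinuities \cite{CHWX}. There, too, the flow becomes parallel downstream.

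Real swirling jets often do something else. They leave the axis and flow around a nearly stagnant region, a phenomenon called \emph{vortex breakdown}. For flows in a pipe, Benjamin \cite{Be} gave a theory based on a variational principle for the flow force. Keller, Egli and Exley \cite{KEE} analyzed transitions to states with a stagnant core, and Wang and Rusak \cite{WR} studied minimizers in a finite pipe. For a free jet in still fluid, the configuration of \cite{BP}, Billant, Chomaz and Huerre \cite{BCH} observed that the jet can open into a conical sheet; see \cite{MM} for computations. They also noted that a stagnation point at the vertex of an open cone requires, by Bernoulli's law,
\begin{equation}\label{bch}
\int_0^\infty\frac{u_\theta^2}{r}\,dr=\frac12u_x(0)^2
\end{equation}
upstream. This is only a necessary condition. We know of no existence proof for the conical flow, compressible or not.

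The aim of this paper is to give one. We show that conical solutions exist when \eqref{bch} holds, and also for every smaller nonzero swirl. In the latter case the inner boundary of the sheet is a second contact discontinuity. Thus the far field found in \cite{BP} is not the only one available to a swirling jet, however weak the swirl.

The idea is as follows. The stream function minimizes an action in which a straight jet costs its flow force $\cS_0$ per unit length. A thin sheet far from the axis costs an amount $Q$ per unit length in any direction, and swirl makes $\cS_0<Q$. A least-time ray leaves a fast lane at a critical angle, and here the angle is given by $\cos\beta=\cS_0/Q$. To turn this picture into a proof, we first show that the given jet is the strict global minimizer of the flow force. For this we compare the gas with a fluid whose density is frozen along streamlines, and use an explicit calibration that works up to \eqref{bch}. We then force the flow through a distant cylinder $r=R$ and let $R\to\infty$. The local analysis of the free boundaries adapts the methods of Alt, Caffarelli and Friedman \cite{AC,ACF84}; we include proofs because our functional is not covered there. The vertex is located by an extinction estimate and the balance of radial momentum.

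Section \ref{s2} states the problem and the main theorem. Section \ref{s3} gives the variational formulation. Section \ref{s4} solves the problem in cut-off domains, with uniform estimates. Section \ref{s5} passes to the limit and determines the far field.

\section{Main Theorems}\label{s2}

Put $y=r^2/2$. Let $\bar\rho>0$, $\bar u_x>0$ and $\Omega$ be smooth functions of $y\in[0,\frac12]$, and define
\[
W=\bar\rho\,\bar u_x^2,\qquad \Xi=\bar\rho\,\Omega^2,\qquad \Pi(y)=\int_y^{1/2}\Xi(t)\,dt .
\]
Given an ambient pressure $p_0$, the \emph{columnar jet} is the solution
\begin{equation}\label{jet}
\bar\bu=\bar u_x\mathbf e_x+r\Omega\,\mathbf e_\theta,\qquad \rho=\bar\rho,\qquad \bar p=p_0-\Pi\qquad\text{for }r<1,
\end{equation}
with $\bu=0$ and $p=p_0$ for $r>1$. The density of the gas at rest is any positive constant. Let $\bar q(y)$ be the speed that a particle of the jet has, by Bernoulli's law, when it is brought to the pressure $p_0$:
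\[
\bar q^2=|\bar\bu|^2-\frac{2\gamma}{\gamma-1}\frac{\bar p}{\bar\rho}\Bigl[\Bigl(\frac{p_0}{\bar p}\Bigr)^{\frac{\gamma-1}{\gamma}}-1\Bigr].
\]
In the incompressible case, $\bar q^2=|\bar\bu|^2-2\Pi/\bar\rho$. The flow force of the jet, and its momentum flux at ambient pressure, are
\begin{equation}\label{SQ}
\cS_0=\int_0^{1/2}(W-\Pi)\,dy,\qquad Q=\int_0^{1/2}\bar\rho\,\bar u_x\,\bar q\,dy .
\end{equation}

\begin{problem}\label{prob}
Find an axisymmetric weak solution in $\R^3$, and locally bounded functions $g_-$ on $[0,\infty)$ and $g_+$ on $(1,\infty)$, with the following properties.
\begin{itemize}
\item[(a)] $g_-(r)\to g_-(0)=0$ as $r\to0$, and $g_+(r)\to-\infty$ as $r\to1$.
\item[(b)] With $g_+=-\infty$ on $[0,1]$, the set $\cN=\{g_+(r)<x<g_-(r)\}$ is open, and the solution is smooth in it. Outside $\cN$, $\bu=0$ and $p=p_0$.
\item[(c)] Off the axis, $u_r>0$ in $\cN$, and every streamline runs from $x=-\infty$ to $r=\infty$.
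\item[(d)] As $x\to-\infty$, the solution tends to \eqref{jet} locally uniformly in $\{r<1\}$.
\end{itemize}
\end{problem}

The moving gas thus contains the negative $x$-axis, and a stagnant core contains the positive one. We assume that $\Omega\not\equiv0$ and that one of the following holds:
\begin{itemize}
\item[(H1)] $\Xi$ is nonincreasing and $\Pi(0)\le\frac12\min W$;
\item[(H2)] $4\max\Xi<\min W$.
\end{itemize}
Condition (H1) admits, for instance, rigid rotation and the Lamb--Oseen profile. Condition (H2) admits a swirl of any shape. We call the jet \emph{critical} if it is incompressible and $\Pi(0)=\frac12W(0)$. For constant density this is \eqref{bch}.

\begin{theorem}\label{main}
Let $\Omega\not\equiv0$, and assume (H1) or (H2).
\begin{itemize}
\item[(a)] (Existence) Problem \ref{prob} has a solution in each of the following cases:
\begin{itemize}
\item[(i)] the system is incompressible;
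\item[(ii)] the system is \eqref{euler} and $p_0\ge p_*$, where $p_*$ depends only on $\gamma,\bar\rho,\bar u_x,\Omega$;
\item[(iii)] the system is \eqref{euler}, $W_0$ is any constant in $(0,\gamma p_0)$, and
\[
\sigma:=\|W-W_0\|_{C^1}+\|\Xi\|_{C^1}\le\sigma_0,
\]
where $\sigma_0>0$ depends only on $\gamma,p_0,W_0$.
\end{itemize}
In cases (ii) and (iii) the solution is subsonic. The surface $\{x=g_+(r)\}$ is a smooth contact discontinuity. So is $\{x=g_-(r),\ r>0\}$, unless the jet is critical. For a critical jet the velocity tends to zero at the boundary of the stagnant core, including the vertex.

\item[(b)] (Asymptotic state) The equation
\begin{equation}\label{angle}
\cos\beta=\cS_0/Q
\end{equation}
defines an angle $\beta\in(0,\frac\pi2)$. As $r\to\infty$, the solution in (a) satisfies
\begin{equation}\label{cone}
\frac{g_\pm(r)}r\to\cot\beta,\qquad p\to p_0,\qquad \bu-|\bu|(\cos\beta\,\mathbf e_x+\sin\beta\,\mathbf e_r)\to0,
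\end{equation}
uniformly in $\cN$. Moreover, $r\,(g_--g_+)(r)$ has a finite positive limit.
\end{itemize}
\end{theorem}

A solution of Problem \ref{prob} that satisfies \eqref{cone} for some $\beta\in(0,\frac\pi2)$ will be called a \emph{conical breakdown} of the jet.

\begin{corollary}[Sharp range of swirl]\label{sharp}
Consider an incompressible jet with $\bar\rho=1$, constant axial velocity $U$, and $|\Omega|$ nonincreasing. It has a conical breakdown if and only if
\[
0<\int_0^1\frac{\bar u_\theta^2}{r}\,dr\le\frac{U^2}2 .
\]
\end{corollary}

\begin{remark}[Rigid rotation]
For $U=1$ and constant $\Omega$, the range is $0<|\Omega|\le1$, and
\[
\cos\beta=\frac{3\Omega^2(4-\Omega^2)}{4\bigl[(1+\Omega^2)^{3/2}-(1-\Omega^2)^{3/2}\bigr]} .
\]
Thus $\beta\sim|\Omega|/\sqrt2$ for weak swirl, and $\beta\approx37.3^\circ$ for the critical jet.
\end{remark}

\begin{remark}
Case (iii) is the regime of \cite{BP}: a nearly uniform jet with weak swirl, at any subsonic Mach number. By (d), translates of our solution follow the columnar jet as closely and for as long as we like, and then leave every cylinder. We make no claim about uniqueness or dynamical stability, and strong swirl at high subsonic Mach number is not covered.
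\end{remark}

\section{Reformulation of Problem \ref{prob} via the stream function}\label{s3}

\subsection{The variational problem}
If $(\bu,\rho,p)$ is a solution and $k>0$ is constant along streamlines, then $(\bu/k,k^2\rho,p)$ is also a solution \cite{MP}. This substitution preserves $W,\Xi,\cS_0,Q$ and the Mach number. We may therefore assume that $p=p_0\rho^\gamma$, or that $\rho=1$ in case (i). Let $h$ be the enthalpy, measured from its ambient value. Then $p-p_0=P(h)$ and $\rho=P'(h)$, where
\[
P(h)=p_0\Bigl[\Bigl(1+\frac{(\gamma-1)h}{\gamma p_0}\Bigr)^{\frac\gamma{\gamma-1}}-1\Bigr],\qquad\text{or }P(h)=h\text{ in case (i)}.
\]
For the gas, the squared sound speed is $P'/P''=\gamma p_0+(\gamma-1)h$. We write $\bar h$ for the enthalpy of the jet.

In cases (ii) and (iii) we modify $P$ on $\{h<-h_*\}$. We multiply $P''$ by a smooth cut-off with values in $[0,1]$, equal to $1$ for $h\ge-h_*$ and to $0$ for $h\le-2h_*$. In case (ii) we take $h_*=p_0^{1/2}$. In case (iii) we fix $h_*>0$ so that
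\begin{equation}\label{hstar}
\gamma p_0-2(\gamma-1)h_*>W_0+4h_* .
\end{equation}
For large $p_0$, respectively small $\sigma$, we then have $\bar h\ge-h_*$ and
\begin{equation}\label{P}
\kappa\le P'(h)\le\kappa^{-1},\qquad 0\le P''(h)\le\kappa^{-1},\qquad P'(h)-v^2P''(h)\ge\kappa
\end{equation}
whenever $h=e-\frac12v^2$ and $0\le e\le\frac12\max\bar q^2$. The constant $\kappa>0$ is independent of $p_0$ in case (ii) and of the jet in case (iii). The cut-off is removed in Section \ref{s52}.

Let $\bar\psi=\int_0^{\min\{y,1/2\}}\bar\rho\bar u_x\,dy$, and let $m$ be its maximum. For $z\in[0,m]$, let $t=t(z)\in[0,\frac12]$ be the value of $y$ at which $\bar\psi=z$. Put $q(z)=\bar q(t)$ and $\Lambda(z)=2t\,\Omega(t)$, so that $Q=\int_0^mq\,dz$. Define
\begin{equation}\label{e}
e(z,r)=\frac{q(z)^2}2-\frac{\Lambda(z)^2}{2\max\{r^2,2t\}}
=\Bigl(\frac W{2\bar\rho}+\bar h\Bigr)(t)+\frac{\Xi}{\bar\rho}(t)\Bigl(t-\frac{t^2}y\Bigr)_+ .
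\end{equation}
Then $|e_z|\le C$ and $|e_r|\le C\min\{r,r^{-3}\}$. In case (iii) both bounds hold with $C\sigma$ in place of $C$. By convexity, $P(e)\ge\frac12W(t)-\Pi(t)$, with strict inequality for the gas. Under (H2) the right side is positive. Under (H1) it is at least $\Pi(0)-\Pi(t)\ge ct$. Hence
\begin{equation}\label{elow}
c\,(q(0)^2+z)\le e(z,r)\le C\,(q(0)^2+z),
\end{equation}
and $q(0)=0$ exactly when the jet is critical.

For $\xi\ge0$ set
\[
F(\xi,e)=\max_{v\ge0}\bigl\{\xi v+P(e-\tfrac12v^2)\bigr\}.
\]
At the maximum, with $h=e-\frac12v^2$ and $\rho=P'(h)$, we have
\begin{equation}\label{F}
\xi=\rho v,\qquad F_\xi=v,\qquad F_e=\rho,\qquad F-\xi F_\xi=P(h).
\end{equation}
By \eqref{P}, the function $\bp\mapsto F(|\bp|,e)$ is smooth, its Hessian lies between $\kappa$ and $\kappa^{-1}$, and $F_{\xi e}$ is bounded. In particular, $F$ is comparable to $\xi^2+e$, and $h$ decreases as $\xi$ increases.

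For a function $0\le\psi(x,r)\le m$ on the half-plane $r>0$, put
\[
\cL[\psi]=F\Bigl(\frac{|\nabla\psi|}r,e(\psi,r)\Bigr)\mathbf 1_{\{0<\psi<m\}},\qquad J(\psi;U)=\iint_U\cL[\psi]\,r\,dr\,dx .
\]
Since $F$ is convex in the gradient and $F(0,e)\ge0$, the functional $J$ is lower semicontinuous under weak $H^1_{\rm loc}$ convergence. Also
\begin{equation}\label{lattice}
\cL[\max\{\phi,\psi\}]+\cL[\min\{\phi,\psi\}]=\cL[\phi]+\cL[\psi]\quad\text{a.e.}
\end{equation}
If $\psi\le\bar\psi$, the maximum in \eqref{e} equals $r^2$. We then define a flow in $\{0<\psi<m\}$ by \eqref{F} with $\xi=|\nabla\psi|/r$, and by
\begin{equation}\label{flow}
\rho u_x=\frac{\psi_r}r,\qquad \rho u_r=-\frac{\psi_x}r,\qquad u_\theta=\frac{\Lambda(\psi)}r,\qquad p=p_0+P(h).
\end{equation}
Elsewhere the gas is at rest at pressure $p_0$. The Euler--Lagrange equation of $J$ is
\begin{equation}\label{EL}
\partial_ru_x-\partial_xu_r=\dv_{x,r}\frac{\nabla\psi}{\rho r}=\rho r\Bigl(\frac{(q^2)'(\psi)}2-\frac{\Lambda\Lambda'(\psi)}{r^2}\Bigr).
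\end{equation}
Together with $h+\frac12|\bu|^2=\frac12q(\psi)^2$, it gives the momentum equations in Crocco's form. The jet $\bar\psi$ solves \eqref{EL} for $0<r<1$.

\begin{theorem}\label{thm3}
Assume $\Omega\not\equiv0$, (H1) or (H2), and \eqref{P}. Then there is a function $0\le\psi\le\bar\psi$, nonincreasing in $x$, for which \eqref{flow} solves Problem \ref{prob} with the pressure law $P$. The boundaries of the flow have the properties stated in Theorem \ref{main}(a). Moreover,
\begin{equation}\label{lip}
|\nabla\psi|\le C_*r,
\end{equation}
where $C_*$ depends only on $\kappa$, on upper and lower bounds for $m$, and on the upper bounds for $e$, $e_z$, $e_r$ and $\bar\psi/r^2$.
\end{theorem}

\subsection{The jet minimizes the flow force}
A \emph{profile} is a function $\phi$ of $y$, locally in $H^1$, with $0\le\phi\le m$ and $\phi(0)=0$. Its flow force is $\cS(\phi)=\int_0^\infty\cL[\phi]\,dy$. By \eqref{F}, $\cS(\bar\psi)=\cS_0$.

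\begin{lemma}\label{force}
Let $\phi$ be a profile with $\phi=m$ for large $y$. If $\phi\ge\bar\psi$, then $\cS(\phi)\ge\cS_0$. If $\phi\le\bar\psi$ and $\phi\not\equiv\bar\psi$, then $\cS(\phi)>\cS_0$. Furthermore, $0<\cS_0<Q$.
\end{lemma}

\begin{proof}
\textbf{1.} (\emph{Freezing the density}) Write $t=t(\phi(y))$. Choose an interval $(a,b)$ on which $0<t<\frac12$, with $t(a)=0$ and $t(b)=\frac12$. By convexity, $P(h)\ge-\Pi(t)+\bar\rho(t)(h-\bar h(t))$. Inserting this in the definition of $F$ gives
\[
\cL[\phi]\ge\tfrac12W(t)(t'^2+1)-\Pi(t)+\Xi(t)(t-t^2/y)_+ .
\]
Since $\int_a^bW(t)t'\,dy=\int_0^{1/2}W$ and $\cL\ge0$, we obtain
\begin{equation}\label{DR}
\cS(\phi)-\cS_0\ge\frac12\int_a^bW(t)(t'-1)^2dy+\mathcal R,
\end{equation}
where
\[
\mathcal R=\int_a^b\bigl[\Xi(t)(t-t^2/y)_+-\Pi(t)\bigr]dy+\int_0^{1/2}\Pi .
\]
If $\phi\ge\bar\psi$, then $b\le\frac12$ and $\Pi(t)\le\Pi(y)$, so $\mathcal R\ge0$. From now on $\phi\le\bar\psi$, so that $t\le y$.

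\textbf{2.} (\emph{A calibration}) We claim that if $t(a)=0$, $t(b)=1$ and $0<t\le\min\{y,1\}$ on $(a,b)$, then
\begin{equation}\label{cal}
\int_a^b\Bigl(t'^2+2t-\frac{t^2}y\Bigr)dy\ge\frac32,
\end{equation}
with equality only if $t\equiv y$. Put $\omega=t/y\in[0,1]$ and
\[
V(t,y)=\frac{t\omega}2+t^2\Bigl(\frac34-\frac\omega2\Bigr)+\frac{t^2(1-t)(1-\omega)^2}4 .
\]
Then $V(0,y)=0$ and $V(1,y)=\frac34$. With $G=(1-\omega)(2-\frac34t)+\omega(1+\frac12t)$, we compute
\begin{gather*}
V_t=\omega+t(1-\omega)G,\qquad 2V_y=-\omega^2+t\omega^2+t\omega^2(1-t)(1-\omega),\\
2t-t\omega-V_t^2-2V_y=t(1-\omega)^2\bigl[2-\omega+\tfrac32t\omega-tG^2\bigr].
\end{gather*}
The bracket is concave in $\omega$. At $\omega=0$ it equals $2-t(2-\frac34t)^2\ge2-\frac{128}{81}$. At $\omega=1$ it equals $1+\frac12t-t^2-\frac14t^3\ge\frac14$. So it is positive. Since $t'^2\ge2V_tt'-V_t^2$, the integrand in \eqref{cal} is at least $2\frac{d}{dy}V(t(y),y)$, with strict inequality where $\omega<1$. This proves the claim.

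\textbf{3.} (\emph{Case} (H1)) Write $\Xi(t)=\int_{(t,1/2]}(2\tau)^{-1}d\nu(\tau)$ with a measure $\nu\ge0$. Then $\Pi(t)=\int(2\tau)^{-1}(\tau-t)_+\,d\nu$, and $\nu$ has total mass $2\Pi(0)\le\min W$. Using $\int_{\{t<\tau\}}t'\,dy=\tau$, we bound the right side of \eqref{DR} from below by
\[
\frac12\int\Bigl\{\int_{\{t<\tau\}}\Bigl[t'^2+\frac1\tau\Bigl(2t-\frac{t^2}y\Bigr)\Bigr]dy-\frac{3\tau}2+\int_{\{t\ge\tau\}}(t'-1)^2dy\Bigr\}d\nu(\tau).
\]
The first integrand is nonnegative. Apply \eqref{cal}, scaled by $\tau$, up to the first point where $t=\tau$. It shows that the expression in braces is nonnegative, and that it vanishes only if $t\equiv y$ on $(a,b)$.

\textbf{4.} (\emph{Case} (H2)) Put $\zeta=y-t$ and $\mathcal D=\int_a^b\zeta'^2dy$. We have $\int_0^{1/2}\Pi=\int_a^b\Pi(t)t'\,dy$, and an integration by parts gives
\[
\mathcal R=\int_a^b\Xi(t)\Bigl[a-\frac{\zeta^2}y+(\zeta-a)\zeta'\Bigr]dy .
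\]
By the Cauchy--Schwarz inequality, $(\zeta-a)^2\le(y-a)\mathcal D$ and $\zeta^2/y\le a+(\zeta-a)^2/(y-a)$. Hence $\mathcal R\ge-2(b-a)\mathcal D\max\Xi$. If $b-a>1$, then $\mathcal D\ge\frac14(b-a)$, and we use instead $\mathcal R\ge-\Pi(0)(b-a)$. In both cases $\mathcal R\ge-2\mathcal D\max\Xi$. So $\cS(\phi)>\cS_0$ if $\mathcal D>0$. If $\mathcal D=0$, then $\zeta\equiv a$, and $\mathcal R>0$ unless $a=0$.

In Steps 3 and 4, then, $\cS(\phi)\le\cS_0$ forces $\phi=\bar\psi$ on $[0,\frac12]$ and $\cL[\phi]=0$ a.e.\ beyond. Hence $\phi=\bar\psi$.

\textbf{5.} Clearly $\cS_0>0$. By \eqref{elow}, $\int_0^mdz/q<\infty$. So there is a profile that vanishes for $y\le1$ and then rises to $m$ with $\phi_y=q(\phi)$. Since $e\le\frac12q^2$ and $F(q,\frac12q^2)=q^2$, it has $\cS(\phi)\le Q$. Thus $\cS_0<Q$.
\end{proof}

\section{Free boundary problems in cut-off domains}\label{s4}

\subsection{Variational framework}
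Let $2<R\le\infty$. A \emph{monotone minimizer in $\{r<R\}$} is a function $0\le\psi\le\bar\psi$ of locally finite energy, nonincreasing in $x$, such that
\[
J(\psi;U)\le J(\phi;U)
\]
whenever $U=(-L,L)\times(0,R')$ with $R'<R$, $0\le\phi\le m$, $\phi=0$ on the axis, and $\phi=\psi$ outside $U$.

\begin{proposition}\label{cut}
For each finite $R>2$ there is a monotone minimizer in $\{r<R\}$ with $\psi=\frac12\bar\psi$ at the point $(x,r)=(0,\frac12)$.
\end{proposition}

We state the local estimates at the natural scale of each point. Let $D_s$ denote a disc of radius $s$. For $X_0=(x_0,r_0)$ with $0<r_0<R-1$, put
\[
\ell=\tfrac12\min\{r_0,r_0^{-1}\},\qquad w(X)=\frac{\psi(X_0+\ell X)}{\ell r_0},\qquad M=\frac m{\ell r_0}\ge2m .
\]
Then $0\le w\le C$ in $D_1$, and $w$ minimizes $\int f(X,w,\nabla w)\mathbf 1_{\{0<w<M\}}$, where
\[
f(X,z,\bp)=\varrho\,F\bigl(|\bp|/\varrho,\ e(\ell r_0z,r_0\varrho)\bigr),\qquad\varrho=1+\ell X_2/r_0\in[\tfrac12,\tfrac32].
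\]
Uniformly in $X_0$,
\begin{equation}\label{f}
c\le D^2_{\bp}f\le C,\qquad f_{\bp}=\frac{\bp}{\rho\varrho},\qquad |f_z|+|f_{\bp z}|\le C,\qquad |f_{\bp X}|\le C(1+|\bp|).
\end{equation}

\begin{lemma}\label{local}
Let $\psi$ be a monotone minimizer.
\begin{itemize}
\item[(a)] It is smooth in $\{0<\psi<m\}$ and solves \eqref{EL} there.
\item[(b)] $|\nabla w|\le C$ in $D_{1/2}$, with $C$ depending only on the quantities listed after \eqref{lip}. For a critical jet, also $|\nabla w|\le C\sqrt w$.
\item[(c)] Let $Y\in D_{1/2}$ and $s\le s_0$. If $Y\in\overline{\{w<M\}}$, then $\sup_{D_s(Y)}(M-w)\ge cs$. If $Y\in\overline{\{w>0\}}$, then $\sup_{D_s(Y)}w\ge cs$; for a critical jet, $cs$ is replaced by $cs^2$.
\end{itemize}
\end{lemma}

\begin{lemma}\label{reg}
Let $\Gamma$ be $\partial\{\psi<m\}$ or, if the jet is not critical, $\partial\{\psi>0\}$, taken in $\{0<r<R-1\}$. Then $\Gamma$ is a smooth curve, $\psi$ is smooth up to $\Gamma$, and $h=0$ on $\Gamma$. The gradient of $w$ is uniformly H\"older continuous up to $\Gamma$. For every jet and every $\delta>0$ there is $\delta'>0$ such that
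\begin{equation}\label{modulus}
0<\min\{w(0),M-w(0)\}\le\delta'\quad\Longrightarrow\quad|h(X_0)|\le\delta .
\end{equation}
\end{lemma}

The constants in these lemmas do not depend on $\psi$, $R$ or $X_0$. The one exception is Lemma \ref{local}(c) for a critical jet, where they depend on a lower bound for $r_0$. In case (iii) they do not depend on the jet.

We use the Harnack inequality, the De Giorgi and Schauder estimates, and the Hopf lemma \cite{GT,LU}, together with two further facts.
\begin{itemize}
\item[(E1)] Bounded minimizers of an integrand lying between $c|\bp|^2$ and $C(1+|\bp|^2)$ satisfy interior H\"older estimates \cite{GG}.
\item[(E2)] Let $\mathbf a(X,z,\bp)$ be uniformly elliptic in $\bp$, and H\"older continuous in $(X,z)$ with constant $C(1+|\bp|)$. Then bounded weak solutions of $|\dv\mathbf a(X,w,\nabla w)|\le C$ satisfy interior $C^{1,\alpha}$ estimates \cite{Lie}. They lie in $W^{2,2}_{\rm loc}$ if the dependence on $(X,z)$ is Lipschitz \cite{LU}.
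\end{itemize}

\subsection{Proof of Lemma \ref{local}}
(a) By (E1), $w$ is uniformly H\"older continuous. In particular, the sets $\{w=0\}$ and $\{w=M\}$ are a fixed distance apart. In the open set $\{0<w<M\}$, minimality gives $|\dv f_{\bp}|\le C$. So (E2) and the Harnack inequality apply there. Equation \eqref{EL} holds where $\psi<\bar\psi$. It also holds a.e.\ where $\psi=\bar\psi$, because the first and second derivatives of the two functions agree a.e.\ on that set. Schauder estimates now give smoothness.

(b) Let $w(Y)>0$, and suppose that the distance $d$ from $Y$ to $\{w=0\}$ is small. Put $\hat w(X)=w(Y+dX)/d$ and $A=\hat w(0)$. In the new variables, the bounds for $f_z,f_{\bp z},f_{\bp X}$ in \eqref{f} gain a factor $d$. We claim that
\begin{equation}\label{growth}
A\le C(q(0)+d).
\end{equation}
Suppose that $A$ is much larger than $q(0)+d$. The Harnack inequality gives $\hat w\ge cA$ in $D_{1/2}$. On the annulus $\frac12<|X|<2$, take $\phi=c'A(|X|^{-N}-2^{-N})$, with $N$ large and then $c'$ small. Then $\phi\le\hat w$ on the boundary, $|\nabla\phi|\ge cA$, and $\dv f_{\bp}(X,\phi,\nabla\phi)\ge cA$. Compare $\hat w$ with $\max\{\hat w,\phi\}$. Uniform convexity and an integration by parts give
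\[
0\ge\int_{\{\hat w<\phi\}}\Bigl[(cA-Cd)(\phi-\hat w)+c|\nabla(\phi-\hat w)|^2-Cq(0)^2\mathbf 1_{\{\hat w=0\}}\Bigr].
\]
On $\{\hat w=0\}$ we have $\nabla\hat w=0$ a.e., so the second term dominates the third. Hence $\hat w\ge\phi$. This is impossible, since $\hat w$ has a zero on $|X|=1$.

The same argument applies to $M-w$, with $1$ in place of $q(0)$. The Harnack inequality and (E2) now give $|\nabla w|\le C$. For a critical jet, \eqref{growth} reads $w\le Cd^2$, and the equation is $|\dv(\nabla w/\varrho)|\le C$. The Harnack inequality and the gradient estimate on a disc of radius $c\sqrt{w(Y)}$ give $|\nabla w(Y)|\le C\sqrt{w(Y)}$.

(c) Let the jet be non-critical. Suppose that $\hat w=w(Y+s\,\cdot)/s\le\varepsilon$ in $D_1$. Let $\phi=0$ in $D_{1/2}$ and $\phi=\varepsilon(2^N-|X|^{-N})/(2^N-1)$ elsewhere in $D_1$. For large $N$ and $s\ll\varepsilon$, we have $\dv f_{\bp}(X,\phi,\nabla\phi)\le-c\varepsilon$ in the annulus. Comparison with $\min\{\hat w,\phi\}$, followed by the trace inequality, gives
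\[
\int_{D_{1/2}}\bigl(|\nabla\hat w|^2+\mathbf 1_{\{\hat w>0\}}\bigr)\le C\varepsilon\int_{\partial D_{1/2}}\hat w\le C\varepsilon\int_{D_{1/2}}\bigl(|\nabla\hat w|^2+\mathbf 1_{\{\hat w>0\}}\bigr).
\]
For a fixed small $\varepsilon$ this forces $\hat w=0$ in $D_{1/2}$. The proof for $M-w$ is the same, for every jet.

For a critical jet, \eqref{e} and \eqref{elow} show that $e_z\ge c$ when $z$ is small and $t\le y/2$. So $\dv(\nabla w/\varrho)\ge c$ where $w$ is small and positive. The maximum principle for $w-c'|X-Y|^2$ in $\{w>0\}\cap D_s(Y)$ gives the bound $cs^2$. \qed

\begin{remark}\label{limits}
Locally uniform limits of uniformly Lipschitz minimizers are minimizers. This remains true if the integrands converge locally uniformly, and if $M\to\infty$. Indeed, let $w_n\to w$, and let $\phi$ be a competitor for $w$. Use $\eta\phi+(1-\eta)w_n$ as a competitor for $w_n$, where $\eta=1$ on the support of $\phi-w$. In the limit, the layer $\{0<\eta<1\}$ costs at most a constant times its area, which we may take arbitrarily small. Lower semicontinuity finishes the argument. For monotone minimizers it also works up to the axis, because $|\nabla\psi|\le Cr$.
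\end{remark}

\subsection{Proof of Lemma \ref{reg}}
We treat $\partial\{w>0\}$. The other boundary is handled by passing to $M-w$.

\textbf{1.} (\emph{Blow-up limits}) Fix $e_0>0$ and $\lambda=\sqrt{2e_0}$. Let $\mathcal G$ be the class of minimizers $w\ge0$ of $\int F(|\nabla w|,e_0)\mathbf 1_{\{w>0\}}$ in $\R^2$ that have a zero and obey a fixed Lipschitz bound. We show that every nonzero $w\in\mathcal G$ is a translate of $\lambda(X\cdot\mathbf n)_+$ for some unit vector $\mathbf n$.

Let $\lambda'$ be the supremum of $|\nabla w|$ over the class. Normalize a maximizing sequence so that the point is the origin and its distance to the zero set is $1$. By Remark \ref{limits} and (E2), some $w\in\mathcal G$ attains $\lambda'$ at a point of $\{w>0\}$. The strong maximum principle for a directional derivative shows that $w$ is affine on the component $U$ of that point. So $U$ is a half-plane.

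The function $w_1=w\mathbf 1_U$ is itself a minimizer. Indeed, a competitor $\phi$ for $w_1$ gives the competitor $\max\{\phi,w-w_1\}$ for $w$, whose energy is at most the sum of the energies of $\phi$ and $w-w_1$. A domain variation for $w_1$ gives $F-\xi F_\xi=0$ at $\xi=\lambda'$. By \eqref{F}, $\lambda'=\lambda$. Consequently $P(h)\ge0$ on $\{w>0\}$ for every $w\in\mathcal G$.

Next, let $\phi\ge0$ be Lipschitz with compact support. Compare $w$ with $(w-\phi)_+$, and test the equation with $\min\{w,\phi\}$. By \eqref{F}, this gives
\[
\int_{\{0<w\le\phi\}}P(h)\le C\int|\nabla\phi|^2 .
\]
In the plane, a logarithmic cut-off $\phi$ can exceed $w$ on any given disc and have arbitrarily small Dirichlet integral. So $P(h)=0$ and $|\nabla w|=\lambda$ on $\{w>0\}$. As before, every component is a half-plane on which $w$ is affine. If there were two, a blow-down would give $\lambda|X\cdot\mathbf n|\in\mathcal G$. This function would minimize $\int F(|\nabla w|,e_0)$, which is false because it is not a weak solution.

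\textbf{2.} (\emph{Flatness}) By Step 1, Lemma \ref{local} and compactness, the following holds uniformly. At a point $Y\in\Gamma$ and for small $s$, the function $w(Y+s\,\cdot)/s$ is arbitrarily close in $D_1$ to a half-plane solution. By Lemma \ref{local}(c), $w$ vanishes on almost a half of $D_s(Y)$. Applying (E2) at the scale $d=\operatorname{dist}(\cdot,\Gamma)$, we find that $h\to0$ uniformly as $d\to0$. In particular, $v\ge c$ near $\Gamma$.

\textbf{3.} (\emph{H\"older estimates}) Where $v>0$, write $(u_x,u_r)=v\bm\tau$ with $\bm\tau=(\cos\vartheta,\sin\vartheta)$, and put $\mathbf n=(-\sin\vartheta,\cos\vartheta)$. Since $u_r\ge0$, we may take $\vartheta\in[0,\pi]$. The momentum and mass equations give the classical system
\begin{equation}\label{CR}
\begin{split}
v^2\partial_{\bm\tau}\vartheta&=-\partial_{\mathbf n}h+\frac{u_\theta^2}r\cos\vartheta,\\
v^2\partial_{\mathbf n}\vartheta&=\Bigl(1-\frac{v^2P''}{P'}\Bigr)\partial_{\bm\tau}h-\frac{v^2+u_\theta^2}r\sin\vartheta .
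\end{split}
\end{equation}
Thus, near $\Gamma$ and in the scaled variables, each of $h$ and $\vartheta$ solves an equation $\dv(\mathbf A\nabla\,\cdot\,+\mathbf b)=0$ with $\mathbf A$ uniformly elliptic and $\mathbf b$ bounded.

For $k>0$, the functions $(\pm h-k)_+$ vanish near $\Gamma$ and extend by zero to subsolutions. By Step 2, they vanish on a fixed fraction of each small disc centered on $\Gamma$. De Giorgi's oscillation lemma gives $|h|\le Cd^\alpha$. Now take a disc of radius $d/2$ centered at distance $d$ from $\Gamma$. Caccioppoli's inequality and \eqref{CR} bound $\int|\nabla\vartheta|^2$ over it by $Cd^{2\alpha}$. So $\vartheta$ oscillates by at most $Cd^\alpha$ on the concentric disc of radius $d/4$.

By flatness, two points at distance $s$ from each other are joined by a chain of such discs, with boundedly many of each dyadic size below $Cs$. Summing along the chain shows that $\vartheta$, and hence $\nabla w$, is uniformly H\"older continuous up to $\Gamma$.

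\textbf{4.} Since $\nabla w\ne0$, the level curves near $\Gamma$ are uniformly $C^{1,\alpha}$, and so is $\Gamma$. Take $w$ as an independent variable. The level curves are then described by a $C^{1,\alpha}$ solution of a smooth elliptic equation in divergence form, with the conormal condition $P(h)=0$ on a flat boundary. Difference quotients and Schauder estimates give smoothness.

Finally, Lemma \ref{local}(c) and the Harnack inequality give $w\ge c\min\{d,s_0\}$, so \eqref{modulus} follows from $|h|\le Cd^\alpha$. Near the core of a critical jet, Lemma \ref{local}(b) and \eqref{elow} give $|h|\le Cw$ directly. \qed

\subsection{Proof of Proposition \ref{cut}}
Let $\chi(x)$ equal $1$ for $x\le0$, $1-x$ on $[0,1]$, and $0$ for $x\ge1$. Let $\mathcal K$ be the class of functions $0\le\psi\le\bar\psi$ on $\R\times(0,R)$ with $\psi(x,R)=m\chi(x)$. Define
\[
E(\psi)=\int_\R\Bigl(\int_0^R\cL[\psi]\,r\,dr-\cS_0\mathbf 1_{\{x<0\}}\Bigr)dx .
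\]
Since $F$ increases with $\xi$, Lemma \ref{force} shows that the integrand in $x$ is nonnegative. Also $E(\chi\bar\psi)<\infty$. So $E$ has minimizers in $\mathcal K$, and they form a weakly compact set. Let $\psi$ be one that maximizes $\iint\exp(-|x|)\,\psi$.

For $\tau>0$, the functions $\max\{\psi,\psi(\cdot+\tau,\cdot)\}$ and $\min\{\psi(\cdot-\tau,\cdot),\psi\}$ belong to $\mathcal K$. By \eqref{lattice}, their energies add up to $2E(\psi)$. So both are minimizers, and the choice of $\psi$ gives $\psi(\cdot+\tau,\cdot)\le\psi$.

Let $\phi$ be a competitor that may exceed $\bar\psi$. By Lemma \ref{force}, $\max\{\phi,\bar\psi\}$ has energy at least $\cS_0$ on each cross-section. By \eqref{lattice}, $\min\{\phi,\bar\psi\}$ therefore has no more energy than $\phi$. Thus $\psi$ is a monotone minimizer, and it is continuous.

Since $E(\psi)<\infty$, the limit of $\psi$ as $x\to-\infty$ has flow force at most $\cS_0$, and so equals $\bar\psi$. The limit as $x\to+\infty$ has zero flow force, and so vanishes. A translation in $x$ gives the normalization. \qed

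\section{Free boundary problem in the whole space}\label{s5}

\subsection{Proof of Theorem \ref{thm3}}
\textbf{1.} (\emph{The limit and its two ends}) Let $R\to\infty$ in Proposition \ref{cut}. By Lemma \ref{local}(b) and Remark \ref{limits}, a subsequence converges to a monotone minimizer $\psi$ in $\{r>0\}$. It satisfies \eqref{lip} and the same normalization.

The limits $\psi^\pm$ of $\psi$ as $x\to\pm\infty$ are monotone minimizers that do not depend on $x$. They minimize $\int_0^{y_1}\cL\,dy$ among Lipschitz profiles with the same value at $y_1$. Indeed, a better profile could be inserted on a long interval in $x$, at a bounded cost for the two ends.

Let $\phi$ be $\psi^+$ or $\psi^-$, and let $y_1$ be large. Compare $\phi$ with the profile that vanishes up to $y_1-\phi(y_1)$ and then has slope $1$. This gives
\begin{equation}\label{1d}
\int_0^{y_1}\cL[\phi]\,dy\le C\phi(y_1).
\end{equation}
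Hence $\int_0^\infty\phi\,\mathbf 1_{\{\phi<m\}}dy<\infty$. Since $\phi$ is Lipschitz in $y$, it tends to $0$ or to $m$. In the first case \eqref{1d} gives $\phi\equiv0$. In the second case $\phi(y_1)=m$ for arbitrarily large $y_1$, and Lemma \ref{force} gives $\phi=\bar\psi$. By the normalization,
\begin{equation}\label{ends}
\psi^-=\bar\psi,\qquad\psi^+=0 .
\end{equation}

\textbf{2.} (\emph{The shape of the flow}) In $\{0<\psi<m\}$, the function $\psi_x\le0$ solves a linear elliptic equation. It cannot vanish identically on a component, because $\psi^+=0$. So $\psi_x<0$, that is, $u_r>0$. By \eqref{ends}, each level set $\{\psi=z\}$ with $0<z<m$ is a graph over $\{r>\sqrt{2t(z)}\}$, and $x\to-\infty$ at its lower end. This is property (c). Define
\[
g_-(r)=\sup\{x:\psi(x,r)>0\},\qquad g_+(r)=\sup\{x:\psi(x,r)=m\}.
\]
By \eqref{ends} and Lemma \ref{local}(c), these functions are locally bounded on $(0,\infty)$ and $(1,\infty)$, respectively.

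On the curves $\Gamma$ of Lemma \ref{reg} we have $|\nabla\psi|^2=2r^2e(\psi,r)>0$. Suppose that $\psi_x=0$ at a point of $\Gamma$. The tangent there is parallel to the axis, and differentiating along $\Gamma$ gives $\psi_{xr}=0$. This contradicts the Hopf lemma for $\psi_x$. So these curves are the graphs of smooth functions $g_\pm$. Also, the outer curve cannot touch $r=1$. Hence $g_+(r)\to-\infty$ as $r\to1$.

The flow \eqref{flow} is bounded. It satisfies the Rankine--Hugoniot conditions on the smooth curves, where the speed is $q(0)$ or $q(m)$. Near the core of a critical jet, $|\bu|\le Cd$ and $|p-p_0|\le Cd^2$ locally, where $d$ is the distance to the core. A cut-off in $d$ shows that the equations hold across its boundary. The axis is removable for bounded fields, since it has codimension two. So \eqref{flow} is a weak solution in $\R^3$.

\textbf{3.} (\emph{No filament of moving gas runs along the axis}) We claim that
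\begin{equation}\label{ext}
g_-(r)\le g_-(r_1)+Cr_1^{1/3}\qquad\text{for }0<r<r_1\le\tfrac12 .
\end{equation}
For $x\ge g_-(r_1)$ we have $\psi(x,r_1)=0$. Put $j(x)=\int_0^{r_1}\cL[\psi]\,r\,dr$. Then
\[
c\int_{\{r<r_1\}}(\psi_y^2+\psi)\,dy\le j\le Cr_1^2,
\]
and in particular $\psi^2\le Cjy$. Splitting the integral at $y=j^{1/3}$ gives $\int_{\{r<r_1\}}\psi^2y^{-1}dy\le Cj^{4/3}$.

On $(x,x_2)\times(0,r_1)$, with $x_2>x+L+1$, replace $\psi(x',r)$ by
\[
\Bigl(1-\frac{x'-x}L\Bigr)_+\psi(x,r)+(1-x_2+x')_+\,\psi(x_2,r).
\]
By minimality and \eqref{elow}, for a.e.\ $x$ and $x_2$,
\[
\int_x^{x_2}j\le C\bigl(Lj(x)+L^{-1}j(x)^{4/3}\bigr)+Cj(x_2).
\]
Hence $I(x)=\int_x^\infty j$ is finite. Let $x_2\to\infty$ along a sequence with $j(x_2)\to0$, and take $L=j(x)^{1/6}$. We obtain $I\le C(-I')^{7/6}$. So $I\le Cr_1^{7/3}$, and $(I^{1/7})'\le-c$ as long as $I>0$. This proves \eqref{ext}. It follows that $g_-(r)$ has a limit in $[-\infty,\infty)$ as $r\to0$.

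\textbf{4.} (\emph{The core has a vertex}) The radial momentum equation is
\[
\partial_x(\rho u_xu_r)+\partial_r(\rho u_r^2+p)+\rho\,\frac{u_r^2-u_\theta^2}r=0 .
\]
Suppose that the gas is at rest near the segment $[x_1,x_2]\times\{r_1\}$, and let $\eta\in C_c^\infty(x_1,x_2)$. Multiply by $\eta$ and integrate over $r_1<r<r_2$. By monotonicity, $\int_{x_1}^{x_2}\rho u_r\,dx=(\psi(x_1,r)-\psi(x_2,r))/r$. Since the flow is bounded, we get
\begin{multline}\label{radial}
\Bigl|\int\eta\,(\rho u_r^2+p-p_0)\big|_{r=r_2}dx-\int\!\!\int_{r_1}^{r_2}\eta\,\frac{\rho u_\theta^2}r\,dr\,dx\Bigr|\\
\le C\bigl(\|\eta\|_\infty+r_2\|\eta'\|_\infty\bigr)\int_0^{r_2}\frac{\psi(x_1,r)-\psi(x_2,r)}{r^2}\,dr .
\end{multline}
The last integrand is bounded, because $\psi\le Cr^2$.

Suppose that $g_-(r)\to-\infty$ as $r\to0$. Then \eqref{radial} applies on every interval $[x_1,x_1+1]$, with $r_1$ small. Take $r_2=2$, let $\eta\ge0$ be a translate of a fixed bump, and let $x_1\to-\infty$. The first integral vanishes, and the right side tends to zero by \eqref{ends}. By Fatou's lemma, the double integral has lower limit at least $\Pi(0)\int\eta>0$. This is a contradiction. So the limit of $g_-$ is finite, and we translate in $x$ to make it zero.

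\textbf{5.} (\emph{Regularity on the axis}) In $\cN\subset\R^3$, the field $\mathbf v=u_x\mathbf e_x+u_r\mathbf e_r$ satisfies, also across the axis,
\begin{equation}\label{divcurl}
\operatorname{curl}\mathbf v=-\rho r\,e_z(\psi,r)\,\mathbf e_\theta,\qquad\dv\bigl(P'(e-\tfrac12|\mathbf v|^2)\,\mathbf v\bigr)=0 .
\end{equation}
The curl is locally bounded, and $e(\psi,r)$ is locally Lipschitz. In a ball, $\mathbf v$ is therefore the sum of a H\"older continuous field and a gradient. Applying (E2) to the potential gives an interior H\"older estimate for $\mathbf v$.

The function $\psi/r^2=\int_0^1(\rho u_x)(x,sr)\,s\,ds$ is as regular as $\mathbf v$. Hence so are $\operatorname{curl}\mathbf v$ and the gradient of $e(\psi,r)$. Schauder estimates now give smoothness by induction. Together with \eqref{ends}, these estimates give property (d).

For a critical jet, $\dv\mathbf v=0$, and the curl remains locally bounded across the boundary of the core, by the cut-off of Step 2. So $\mathbf v$ is continuous there, including at the vertex. Also $|u_\theta|\le C\psi/r\le Cr$. This completes the proof. \qed

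\subsection{Proof of Theorem \ref{main}(a)}\label{s52}
Case (i) is Theorem \ref{thm3}. In case (ii), the constant $C_*$ in \eqref{lip} does not depend on $p_0$. So $\bu$ and $h$ are bounded independently of $p_0$. For large $p_0$ we have $h\ge-h_*$, the cut-off is inactive, and the flow is subsonic.

In case (iii), (H2) holds for small $\sigma$. It suffices to show that $h\ge-h_*$ for small $\sigma$, since subsonicity then follows from $|\bu|^2=q^2-2h$ and \eqref{hstar}. Suppose not. Then there are jets with $\sigma_n\to0$, and flows given by Theorem \ref{thm3}, such that $\inf h_n\to h_0<0$. Choose points $X_n$, at radius $r_n$, with $h_n(X_n)\to h_0$. Let $d_n$ be the distance from $X_n$ to the stagnant set. Rescale $\R^3$ about $X_n$ by the length
\[
s_n=\min\{d_n,(1+r_n)^{-1}\}.
\]
After passing to a subsequence, the rescaled stagnant sets converge locally in the Hausdorff sense. Let $U$ be the component of the complement of the limit that contains the unit ball.

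By \eqref{divcurl} and its H\"older estimate, $\mathbf v_n$ converges locally uniformly in $U$. The limit is irrotational and has $e\equiv W_0/2$, and its speed is largest at the origin. Each Cartesian component of the limit solves a linear elliptic equation. By the strong maximum principle, the limit is a uniform flow with $h\equiv h_0$ in $U$.

By \eqref{modulus} and Lemma \ref{local}(b), $|h_n|$ is small near any stagnant point whose distance to the axis is at least a fixed multiple of $s_n$. So $\partial U$ lies in the limit of the rescaled axes, and $U$ contains every point off that line.

If $s_n=(1+r_n)^{-1}$ along a subsequence, this uniform flow makes $\psi_n$ vary by an arbitrarily large amount. That is impossible, since $0\le\psi_n\le m_n\le C$.

So $s_n=d_n$ for large $n$. The nearest stagnant point then approaches the axis in the rescaled variables. The limit flow is parallel to the axis, and $\psi_n/s_n^2$ converges to a multiple of $r^2$. By monotonicity, the core contains a half-line parallel to the axis, at a radius $0<r_1=o(s_n)$, that starts near this point. Apply \eqref{radial} on an interval of length $s_n$ along this half-line, with $r_2=s_n$ and a rescaled bump $\eta$. After division by $s_n$, the right side tends to zero by dominated convergence. So does the swirl term, since $u_\theta^2\le C\sigma_nr^2$. The remaining term tends to $P(h_0)\int\eta\ne0$. This contradiction completes the proof. \qed

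\subsection{Proof of Theorem \ref{main}(b)}
By Lemma \ref{force}, \eqref{angle} defines an angle $\beta\in(0,\frac\pi2)$. Let $X_n\in\overline\cN$ be points of the half-plane with $r_n\to\infty$, and put $w_n(X)=\psi(X_n+X/r_n)$. A subsequence converges to a minimizer $w$ of
\[
\int F\bigl(|\nabla w|,\tfrac12q(w)^2\bigr)\mathbf 1_{\{0<w<m\}}
\]
in $\R^2$, with $\partial_1w\le0$. The convergence is smooth in $\{0<w<m\}$. There $w$ describes a plane Euler flow, and \eqref{CR} holds without the terms containing $1/r$. By Lemma \ref{local}(c), the origin lies in the closure of this set. Comparison with a function that vanishes in $D_{L-1}$ shows that the energy of $w$ in $D_L$ is at most $CL$.

\textbf{1.} (\emph{The pressure}) Let $h_\infty$ be the upper limit of $|h|$ in $\cN$ as $r\to\infty$, and suppose that $h_\infty>0$. Choose $X_n$ with $|h(X_n)|\to h_\infty$. By \eqref{modulus}, $0<w(0)<m$. Let $U$ be the component of $\{0<w<m\}$ that contains the origin. Then $|h|$ attains its maximum over $U$ at the origin.

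Either $\partial_1w<0$ in $U$, or $\partial_1w\equiv0$ in $U$. In the first case, \eqref{CR} gives an elliptic equation for $h$, so $h$ is constant. In the second case the flow is parallel, and again $h$ is constant. By \eqref{modulus}, $U$ has no boundary, so $U=\R^2$. But $|h|=h_\infty$ implies $F\ge c$, which contradicts the energy bound $CL$. Hence $p\to p_0$ uniformly.

\textbf{2.} (\emph{The sheet is locally straight}) For any choice of $X_n$ we now have $h\equiv0$. So $|\nabla w|=q(w)>0$ in $\{0<w<m\}$. By \eqref{CR}, the angle $\vartheta$ is constant on each component. On such a component, $\int_0^wdz/q$ is an affine function with unit gradient. Thus the component is a straight strip of width $\int_0^mdz/q$, with $w=0$ on one side and $w=m$ on the other.

\textbf{3.} (\emph{The angle}) By the axial momentum equation, there is a locally Lipschitz function $\Phi$ with
\[
d\Phi=(\rho u_x^2+p-p_0)\,r\,dr-\rho u_xu_r\,r\,dx=u_x\,d\psi+(p-p_0)\,r\,dr
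\]
and $\Phi=0$ on the axis. For fixed $r$, $\Phi(x,r)=0$ for large $x$. If $r>1$, then $\Phi(x,r)\to\cS_0$ as $x\to-\infty$, by (d) and bounded convergence. Since $|\Phi_x|\le C|\psi_x|$ and $\psi$ is monotone in $x$, it follows that
\[
|\Phi|\le C\psi,\qquad|\Phi-\cS_0|\le C(m-\psi)\qquad\text{for }r>1 .
\]
Integrate $d\Phi$ along a segment that crosses a limit strip from the level $\delta$ to the level $m-\delta$. Letting $n\to\infty$ and then $\delta\to0$, we get
\[
\cS_0=\cos\vartheta\int_0^mq\,dz=Q\cos\vartheta .
\]
Since $\vartheta\in[0,\pi]$, we conclude that $\vartheta=\beta$.

The strips are therefore not parallel to the axis, and monotonicity in $x$ allows only one of them. The velocity converges uniformly up to the smooth boundaries by Lemma \ref{reg}. Near the core of a critical jet, it is small by Lemma \ref{local}(b). This gives the limit of $\bu$ in \eqref{cone}. By Lemma \ref{local}(c), the stagnant sets converge as well, so
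\[
r\,(g_--g_+)(r)\to\frac1{\sin\beta}\int_0^m\frac{dz}{q(z)} .
\]
Finally, the slope $dx/dr$ of the streamline $\{\psi=m/2\}$ tends to $\cot\beta$. Hence $g_\pm(r)/r\to\cot\beta$. \qed

\begin{proof}[Proof of Corollary \ref{sharp}]
The integral in the statement is $\Pi(0)$. If $0<\Pi(0)\le U^2/2$, then (H1) holds and Theorem \ref{main} applies.

Conversely, suppose that a conical breakdown exists. The pressure tends to $p_0$ along every streamline off the axis, so Bernoulli's law gives $\bar q^2\ge0$. Letting $y\to0$, we get $\Pi(0)\le U^2/2$. Next, balance the axial momentum in $\{x>-L,\ r<R\}$, and let $L\to\infty$ and then $R\to\infty$. This gives \eqref{angle}. If $\Omega\equiv0$, then $\cS_0=Q$, which is incompatible with $\beta>0$.
\end{proof}

\end{document}
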